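\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\midp}{mid}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{Commutators and the CAT(0) distortion of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group of polynomial growth which is not virtually abelian.
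We prove that the least distortion with which the ball of radius $R$ in $G$ embeds into a CAT(0) space is of order $\sqrt{\log R}$, and we determine the possible compression functions of Lipschitz maps from $G$ to CAT(0) spaces.
This is the sharp form of non-embedding theorems of Pauls and Li.
Both results come from a square-summability estimate for the displacement of commutators, valid for every isometric action of a finitely generated nilpotent group on a CAT(0) space.
In particular, the vertical versus horizontal Poincar\'e inequality on the Heisenberg group holds for all CAT(0) targets.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $G$ be a finitely generated group of polynomial growth, equipped with a word metric, and suppose that $G$ is not virtually abelian.
The basic example is the discrete Heisenberg group $\HH$.
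It is classical that such a group is at odds with non-positive curvature: by the Solvable Subgroup Theorem \cite[Thm.~II.7.8]{BH}, it has no proper cocompact action on a $\CAT$ space.
The obstruction survives when the action is forgotten.
Semmes \cite{semmes} observed that Pansu's differentiation theorem \cite{pansu} rules out bi-Lipschitz embeddings of the continuous Heisenberg group into Euclidean space, and Pauls \cite{pauls} proved that a non-abelian simply connected nilpotent Lie group admits no quasi-isometric embedding into a $\CAT$ space.
The problem we solve here is to determine how badly such embeddings fail.

\begin{defn}
A map $f\colon M\to X$ of metric spaces has \emph{distortion at most $D$} if, for some $\lambda>0$, we have
$\lambda\, d(x,y)\le d(f(x),f(y))\le D\lambda\, d(x,y)$ for all $x,y\in M$.
We write $c_{\CAT}(M)$ for the infimum of those $D$ for which such a map exists with $X$ a $\CAT$ space.
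The space $X$ may depend on $M$, and it need be neither locally compact nor finite-dimensional.
\end{defn}

Let $B(R)$ be the ball of radius $R$ in $G$.
For linear targets the picture is well understood.
Assouad's construction \cite{assouad} embeds $B(R)$ into Hilbert space with distortion $O(\sqrt{\log R})$.
Austin, Naor and Tessera \cite{ANT} used unitary representations to show that this is optimal for $\HH$.
Lafforgue and Naor \cite{LN} obtained the sharp bounds for $\HH$ in uniformly convex Banach spaces by Littlewood--Paley--Stein theory, and Ryoo \cite{ryoo} extended them to all $G$.
The exponent does depend on the target: Naor and Young \cite{NY} showed that the balls of $\HH$ have $L_1$-distortion of order $(\log R)^{1/4}$.

For $\CAT$ targets, the closest earlier work known to us is that of Li \cite{li1}, who proved by coarse differentiation that $c_{\CAT}(B(R))$ grows at least like $(\log R)^c$ for some $c>0$.
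This left the true rate open, even for $\HH$.
Li later obtained a lower bound $(\log R)^{1/4-o(1)}$ for $\HH$ in Markov $2$-convex targets \cite{li2}, but this class does not contain all trees.
Nor is there a general reduction to Hilbert space, since some expanders embed into $\CAT$ spaces with bounded distortion \cite{kondo}.
See \cite{EMN} for more on the embedding theory of these spaces.

We show that no $\CAT$ space does better than Hilbert space.
Below, $A\asymp B$ means that $A/B$ lies between positive constants depending only on the group and its generating set.

\begin{thm}
\label{thm:distortion}
Let $G$ be a finitely generated group of polynomial growth which is not virtually abelian, with word metric $d$. Then:
\begin{itemize}
\item[(i)] $c_{\CAT}(B(R))\asymp\sqrt{\log R}$ for $R\ge2$;
\item[(ii)] $c_{\CAT}(G,d^{1-\eps})\asymp\eps^{-1/2}$ for $0<\eps\le\frac12$.
\end{itemize}
\end{thm}

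There is an equally precise answer for maps defined on the whole group.
Given a non-decreasing function $\omega\colon[1,\infty)\to[0,\infty)$, we say that a map $f$ has \emph{compression at least $\omega$} if $d(f(x),f(y))\ge\omega(d(x,y))$ whenever $d(x,y)\ge1$.

\begin{thm}
\label{thm:compression}
Let $G$ be as in Theorem \ref{thm:distortion}. The following conditions on $\omega$ are equivalent:
\begin{itemize}
\item[(i)] some Lipschitz map from $G$ to a $\CAT$ space has compression at least $\omega$;
\item[(ii)] some Lipschitz map from $G$ to Hilbert space has compression at least $\omega$;
\item[(iii)] $\int_1^\infty \omega(t)^2\,t^{-3}\,dt<\infty$.
\end{itemize}
\end{thm}

The new assertions are the lower bounds in Theorem \ref{thm:distortion} and the implication (i) $\Rightarrow$ (iii) in Theorem \ref{thm:compression}; the implication (iii) $\Rightarrow$ (ii) is due to Tessera \cite{tessera}.
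We deduce them from a theorem about actions, in which nothing is assumed about properness or about the types of the isometries.
We write $\Gamma'$ for the commutator subgroup of $\Gamma$ and $|\cdot|$ for word length in $\Gamma$.

\begin{thm}
\label{thm:main}
Let $\Gamma$ be a nilpotent group with finite generating set $S$.
There is a constant $C=C(\Gamma,S)$ such that, for every isometric action of $\Gamma$ on a $\CAT$ space $X$ and every $o\in X$,
\[
\sum_{k=0}^\infty 4^{-k}\max\bigl\{d(o,eo)^2 \mid e\in\Gamma',\ |e|\le2^k\bigr\}
\le C\max_{s\in S}d(o,so)^2.
\]
\end{thm}

The triangle inequality bounds each single term on the left, so the content of the theorem is that the sum over all scales obeys the same bound.
For $\HH=\langle a,b\rangle$, with central element $z=a^{-1}b^{-1}ab$, we obtain the vertical versus horizontal inequality, which for Hilbert space goes back to \cite{ANT}, \cite{LN}.

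\begin{cor}
\label{cor:heisenberg}
There is an absolute constant $C$ such that every map $f$ from $\HH$ to a $\CAT$ space which is constant outside a finite set satisfies
\[
\sum_{j=1}^\infty\frac1{j^2}\sum_{x\in\HH}d\bigl(f(xz^j),f(x)\bigr)^2
\le C\sum_{x\in\HH}\Bigl(d\bigl(f(xa),f(x)\bigr)^2+d\bigl(f(xb),f(x)\bigr)^2\Bigr).
\]
\end{cor}

The proof of Theorem \ref{thm:main} uses no harmonic analysis.
It starts from the observation behind coarse differentiation \cite{EFW}, \cite{li1}: the amounts by which the orbit of a generator bends at the various scales are square-summable.
We combine this with a quantitative form of the classical fact that the axes of an isometry fill out a convex set \cite[Ch.~II.6]{BH}.
Let $g$ and $h$ be large powers of two generators.
Far out along the $h$-orbit of $o$, we average to find a point which $g$ moves not much further than it moves $o$.
Convexity then yields a point close to $ho$ whose $g$-orbit is almost a geodesic.
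By nilpotency this orbit diverges sublinearly from the almost geodesic sequence $(hg^jo)_j$, and this forces $gho$ to be close to $hgo$.
Each error term is either a bending term or a small multiple of the sum being estimated, and terms of the second kind can be absorbed.

Section \ref{sec:prelims} collects the facts we need about $\CAT$ spaces and nilpotent groups, and Section \ref{sec:orbits} contains four lemmas on isometries.
The argument just sketched is carried out in Section \ref{sec:negligible}; see in particular Proposition \ref{prop:commutator}.
Theorem \ref{thm:main} and Corollary \ref{cor:heisenberg} are proved in Section \ref{sec:inequality}, and Theorems \ref{thm:distortion} and \ref{thm:compression} in Section \ref{sec:distortion}.
The examples in Section \ref{sec:ex} mark the limits of these results.

\section{Preliminaries}
\label{sec:prelims}

\subsection{Word metrics}

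Word metrics are left-invariant, so $d(x,y)=|x^{-1}y|$, and $B(R)$ is the set of elements of length at most $R$.
We put $[g,h]=g^{-1}h^{-1}gh$.
By Gromov's theorem \cite{gromov}, a finitely generated group of polynomial growth has a nilpotent subgroup of finite index, which may be taken to be torsion-free.
By the growth formula of Bass \cite{bass} and Guivarc'h \cite{guivarch}, such a group satisfies
\begin{equation}
\label{eq:doubling}
\#B(4R)\asymp\#B(R)\qquad(R>0).
\end{equation}

\subsection{CAT(0) spaces}

Let $X$ be a $\CAT$ space.
For $x,y\in X$ and $t\in[0,1]$, let $[x,y]_t$ be the point on the geodesic from $x$ to $y$ at distance $t\,d(x,y)$ from $x$, and let $\midp(x,y)=[x,y]_{1/2}$.
We use three standard inequalities (see \cite[Ch.~II.1, II.2]{BH}):
\begin{gather}
d(x,\midp(y,y'))^2\le\tfrac12d(x,y)^2+\tfrac12d(x,y')^2-\tfrac14d(y,y')^2,\label{eq:CN}\\
d([x,y]_t,[x',y']_t)\le(1-t)\,d(x,x')+t\,d(y,y'),\label{eq:convex}\\
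d(x_1,x_3)^2+d(x_2,x_4)^2\le d(x_1,x_2)^2+d(x_2,x_3)^2+d(x_3,x_4)^2+d(x_4,x_1)^2.\label{eq:quad}
\end{gather}
The third follows by applying the first to $x_1$ and to $x_3$ with the midpoint of $x_2$ and $x_4$, and using the triangle inequality.

For an isometry $g$ of $X$ we put $d_g(x)=d(x,gx)$.
By \eqref{eq:convex}, the functions $d_g$ and $d_g^2$ are convex along geodesics.
Once a base point $o$ is fixed, we write $\ell(g)=d_g(o)$.
Then
\[
\ell(g^{-1})=\ell(g),\qquad \ell(gh)\le\ell(g)+\ell(h),\qquad d_g(ho)=\ell(h^{-1}gh),\qquad d(gho,hgo)=\ell([g,h]).
\]

\subsection{Free nilpotent groups}

Let $F$ be the free nilpotent group of class $r$ on a finite set $S$.
Let $\delta$ be the endomorphism of $F$ with $\delta(s)=s^2$ for $s\in S$.
For $\gamma\in F$ and $k\ge0$ we put
\[
\gamma_k=\delta^k(\gamma).
\]
Thus $s_k=s^{2^k}$ for $s\in S\cup S^{-1}$, and $|\gamma_k|\le2^k|\gamma|$.

The group $F$ is a cocompact lattice in its real Malcev completion $\widehat F$; see \cite[Ch.~II]{raghunathan}.
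The Lie algebra $\mathfrak f=\mathfrak f^1\oplus\dots\oplus\mathfrak f^r$ of $\widehat F$ is the free nilpotent Lie algebra of class $r$ on the elements $\log s$, graded by degree.
The subgroup $F'=F\cap\widehat F'$ is cocompact in $\widehat F'=\exp(\mathfrak f^2\oplus\dots\oplus\mathfrak f^r)$.
For $\lambda>0$, let $\delta_\lambda$ be the automorphism of $\widehat F$ which multiplies $\mathfrak f^j$ by $\lambda^j$, so that $\delta$ is the restriction of $\delta_2$.
Fix a norm on $\mathfrak f$, write $x^{(j)}$ for the component of $x$ in $\mathfrak f^j$, and put $\nu(\exp x)=\max_j\|x^{(j)}\|^{1/j}$.
Then $\nu(\delta_\lambda g)=\lambda\nu(g)$, and Guivarc'h's theorem \cite{guivarch} (see also \cite{breuillard}) says that
\begin{equation}
\label{eq:ballbox}
|g|\asymp\nu(g)\qquad(1\ne g\in F).
\end{equation}
The following consequences are all that we use about the geometry of $F$.

\begin{lem}
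\label{lem:geometry}
There is a constant $C_0\ge1$, depending only on $F$, with the following properties.
\begin{itemize}
\item[(i)] If $|g|\le t$, $|h|\le T$ and $0<t\le T$, then $h^{-1}gh$ and $[g,h]$ have length at most $C_0(t/T)^{1/r}T$.
\item[(ii)] If $g\in F$ and $e\in F'$ have length at most $t$, then $|g^{-N}(ge)^N|\le C_0N^{1-1/r}t$ for all integers $N\ge1$.
\item[(iii)] If $e\in F'$ and $k\ge0$, then $e=\gamma_ke'$ for some $\gamma,e'\in F'$ with $|\gamma|\le C_0(1+2^{-k}|e|)$ and $|e'|\le C_02^k$.
\end{itemize}
\end{lem}

\begin{proof}
We use \eqref{eq:ballbox} throughout, and all implied constants depend only on $F$.

(i). The element $\delta_{1/T}h$ lies in a fixed compact set, and $\|\log\delta_{1/T}g\|=O(t/T)$.
Hence $\|\log\delta_{1/T}(h^{-1}gh)\|=O(t/T)$, so $\nu(h^{-1}gh)=O((t/T)^{1/r}T)$.
The bound for $[g,h]$ follows, because $|g|\le t\le(t/T)^{1/r}T$.

(ii). We may assume $t>0$.
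Write $\delta_{1/t}g=\exp x$ and $\delta_{1/t}(ge)=\exp y$.
Then $x$ and $y$ are bounded and $x^{(1)}=y^{(1)}$.
We have
\[
\delta_{1/(Nt)}\bigl(g^{-N}(ge)^N\bigr)=\exp(-x')\exp(y'),\qquad
x'=\sum_jN^{1-j}x^{(j)},\quad y'=\sum_jN^{1-j}y^{(j)}.
\]
Here $x'$ and $y'$ are bounded and $\|x'-y'\|=O(1/N)$.
The logarithm of $\exp(-x')\exp(y')$ is a polynomial in $(x',y')$ which vanishes on the diagonal, so its norm is $O(1/N)$.
Therefore $\nu(g^{-N}(ge)^N)=O(N^{-1/r}Nt)$.

(iii). Choose a compact set $\Omega$ with $\widehat F'=F'\Omega$, and write $\delta_{2^{-k}}e=\gamma u$ with $\gamma\in F'$ and $u\in\Omega$.
Then $e'=\gamma_k^{-1}e=\delta_{2^k}u$ lies in $F'$ and has length $O(2^k)$.
Moreover, $2^k\nu(\gamma)=\nu(\gamma_k)=O(|e|+|e'|)$.
\end{proof}

\section{Almost straight orbits}
\label{sec:orbits}

In this section $g$, $e$ and $f$ are arbitrary isometries of a $\CAT$ space $X$.

\begin{defn}
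For $x\in X$ and $m\ge1$, the \emph{$m$-step defect} of $g$ at $x$ is
\[
\Delta_m(g,x)=d_g(x)^2-4^{-m}d_{g^{2^m}}(x)^2.
\]
At the base point $o$ we abbreviate this to $\Delta_m(g)$.
\end{defn}

The defect is non-negative by the triangle inequality, it is unchanged when $g$ is inverted, and it telescopes:
\begin{equation}
\label{eq:telescope}
\Delta_m(g,x)=\sum_{i=0}^{m-1}4^{-i}\Delta_1(g^{2^i},x).
\end{equation}
By \eqref{eq:CN},
\begin{equation}
\label{eq:midpoint}
d\bigl(x,\midp(g^{-1}x,gx)\bigr)=d\bigl(gx,\midp(x,g^2x)\bigr)\le\sqrt{\Delta_1(g,x)}.
\end{equation}
We first extend this estimate to longer pieces of an orbit.

\begin{lem}
\label{lem:straight}
Let $N=2^m$. Then $d\bigl(gx,[x,g^Nx]_{1/N}\bigr)\le\sqrt{m\,\Delta_m(g,x)}$.
\end{lem}

\begin{proof}
Put $y_i=[x,g^{2^i}x]_{2^{-i}}$, so that $y_0=gx$ and $y_m=[x,g^Nx]_{1/N}$.
Since $y_{i+1}=[x,\midp(x,g^{2^{i+1}}x)]_{2^{-i}}$, inequalities \eqref{eq:convex} and \eqref{eq:midpoint} give
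$d(y_i,y_{i+1})\le2^{-i}\sqrt{\Delta_1(g^{2^i},x)}$.
Now sum over $i$, and use the Cauchy--Schwarz inequality and \eqref{eq:telescope}.
\end{proof}

Next we show that a point of small defect almost minimizes the displacement nearby.
It is essential that the error is quadratic in $d(x,y)$.

\begin{lem}
\label{lem:minimal}
For all $x,y\in X$ we have $d_g(y)^2\ge d_g(x)^2-2\Delta_1(g,x)-2d(x,y)^2$.
\end{lem}

\begin{proof}
Inequality \eqref{eq:quad} for the points $x,y,gy,gx$ reads
\[
d(g^{-1}x,y)^2+d(y,gx)^2\le2d(x,y)^2+d_g(y)^2+d_g(x)^2.
\]
The left side is at least $\frac12d(g^{-1}x,gx)^2=2d_g(x)^2-2\Delta_1(g,x)$.
\end{proof}

The following parallelogram inequality does not require $g$ and $e$ to commute.

\begin{lem}
\label{lem:parallelogram}
We have $\ell(ge)^2+\ell(ge^{-1})^2\le2\ell(g)^2+\ell(e)^2+\ell(geg^{-1})^2$.
\end{lem}

\begin{proof}
Apply \eqref{eq:quad} to $o,\ go,\ geo,\ geg^{-1}o$.
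The sides have lengths $\ell(g)$, $\ell(e)$, $\ell(g)$ and $\ell(geg^{-1})$.
The diagonals have lengths $\ell(ge)$ and $\ell(eg^{-1})=\ell(ge^{-1})$.
\end{proof}

Finally, averaging along an orbit turns a bound on the displacement of a power of $g$ into a bound on the displacement of $g$.

\begin{lem}
\label{lem:average}
Suppose $g=f^2$, and let $K=2^q$.
For each $x\in X$ there exists $y\in X$ with
\[
d_g(y)\le\frac1K\,d_{g^K}(x)
\qquad\text{and}\qquad
d(x,y)\le\sum_{i=0}^{q-1}d\bigl(x,\midp(f^{-2^i}x,f^{2^i}x)\bigr).
\]
\end{lem}

\begin{proof}
Put $u=f^{2^i}$ and $A_i(w)=\midp(u^{-1}w,uw)$.
By \eqref{eq:convex}, the map $A_i$ is $1$-Lipschitz, so $d(x,A_iw)\le d(x,A_ix)+d(x,w)$.
The points $A_iw$ and $u^2A_iw$ are the midpoints of the segments from $uw$ to $u^{-1}w$ and from $uw$ to $u^3w$.
Hence $d_{u^2}(A_iw)\le\frac12d_{u^4}(w)$, again by \eqref{eq:convex}.
It follows that $y=A_0A_1\cdots A_{q-1}(x)$ has both properties.
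\end{proof}

\section{Negligible elements}
\label{sec:negligible}

In this section the free nilpotent group $F$ acts by isometries on a $\CAT$ space $X$ with base point $o$, and $\ell(s)\le1$ for all $s\in S$.
Thus $\ell(\gamma)\le|\gamma|$ for all $\gamma\in F$.
We fix an integer $n\ge0$, and for a sequence $u=(u_k)_{k\ge0}$ we put
\[
\|u\|=\Bigl(\sum_{k=0}^nu_k^2\Bigr)^{1/2}.
\]
For $c>0$ define
\[
v_k(c)=2^{-k}\max\{\ell(e)\mid e\in F',\ |e|\le c\,2^k\},\qquad V=\|v(1)\|.
\]
Note that $0\le v_k(c)\le c$.
Our aim is to bound $V$ in terms of $F$ alone.

From now on, $O(1)$ denotes a quantity bounded in terms of $F$ and of the auxiliary parameters named in the argument at hand.
\emph{It is always independent of $X$, of the action, of $o$ and of $n$.}

\begin{lem}
\label{lem:shift}
\begin{itemize}
\item[(i)] For each $c>0$ we have $\|v(c)\|\le2cV+O(1)$.
\item[(ii)] For $s\in S\cup S^{-1}$ and $m\ge1$ we have $\sum_{k\ge0}4^{-k}\Delta_m(s_k)\le m$.
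\end{itemize}
\end{lem}

\begin{proof}
(i). Choose $j\in\ZZ$ with $c\le2^j<2c$.
Then $v_k(c)\le2^jv_{k+j}(1)$, where $v_i(1)=0$ for $i<0$.
As $v_i(1)\le1$ for all $i$, we get $\|v(c)\|\le2c(V+\sqrt{|j|})$.

(ii). The numbers $\lambda_k=4^{-k}\ell(s_k)^2$ lie in $[0,1]$, and $4^{-k}\Delta_m(s_k)=\lambda_k-\lambda_{k+m}$.
\end{proof}

We call an expression $\sqrt{\Delta_m(s_{k+j})}$, with $s\in S\cup S^{-1}$ and with $m$ and $j$ independent of $k$, a \emph{bending term}.
By part (ii), a bending term multiplied by $2^{-k}$ defines a sequence of norm $O(1)$.

The triangle inequality bounds $|\ell(s_ke)^2-\ell(s_k)^2|$ only to first order in $\ell(e)$.
Our next result says that for $e\in F'$ the first-order term disappears on summing over the scales.

\begin{prop}
\label{prop:secondorder}
Let $s\in S$ and $c\ge1$, and put
\[
\xi_k(s,c)=4^{-k}\max\bigl\{\,|\ell(s_ke)^2-\ell(s_k)^2| \mid e\in F',\ |e|\le c\,2^k\bigr\}.
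\]
Then $\xi_k(s,c)\le(1+c)^2$ and $\sum_{k=0}^n\xi_k(s,c)\le288\,c^2V^2+O(1)$.
\end{prop}

\begin{proof}
The first bound is clear.
For the second, we begin with the one-sided quantity
\[
\chi_k=4^{-k}\max\{\ell(s_k)^2-\ell(s_ke)^2\mid e\in F',\ |e|\le c\,2^k\}\in[0,1].
\]
Fix $N=2^m$ with $2C_0N^{-1/r}\le1$.
Let $g=s_k$, let $e\in F'$ with $|e|\le c\,2^k$, and put $u=g^N=s_{k+m}$ and $\bar e=g^{-N}(ge)^N$.
Then $\bar e\in F'$, and $|\bar e|\le\frac12c\,2^{k+m}$ by Lemma \ref{lem:geometry}(ii).
Since $\ell(u\bar e)\le N\ell(ge)$, we have
\[
\ell(g)^2-\ell(ge)^2\le\Delta_m(g)+N^{-2}\bigl(\ell(u)^2-\ell(u\bar e)^2\bigr).
\]
Lemma \ref{lem:parallelogram}, applied to $u\bar e$ and $\bar e$, gives
\[
\ell(u)^2-\ell(u\bar e)^2\le\tfrac12\bigl(\ell(u)^2-\ell(u\bar e^{\,2})^2\bigr)+\tfrac12\bigl(\ell(\bar e)^2+\ell(u\bar eu^{-1})^2\bigr).
\]
Here $|\bar e^{\,2}|\le c\,2^{k+m}$ and $|u\bar eu^{-1}|\le3c\,2^{k+m}$.
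Therefore
\[
\chi_k\le4^{-k}\Delta_m(s_k)+\tfrac12\chi_{k+m}+v_{k+m}(3c)^2.
\]
Sum this over $0\le k\le n$.
Shifting a bounded sequence by $m$ changes its sum by $O(1)$, so Lemma \ref{lem:shift}(ii) yields
$\sum_{k=0}^n\chi_k\le2\|v(3c)\|^2+O(1)$.

For the other sign, Lemma \ref{lem:parallelogram} gives
\[
\ell(ge)^2-\ell(g)^2\le\bigl(\ell(g)^2-\ell(ge^{-1})^2\bigr)+\ell(e)^2+\ell(geg^{-1})^2.
\]
Hence $\xi_k(s,c)\le\chi_k+2v_k(3c)^2$, and the sum in question is at most $4\|v(3c)\|^2+O(1)$.
By Lemma \ref{lem:shift}(i), $\|v(3c)\|^2\le72c^2V^2+O(1)$.
\end{proof}

\begin{defn}
For $\gamma\in F'$, let $\mu(\gamma)$ be the sequence $(2^{-k}\ell(\gamma_k))_{k\ge0}$.
We call $\gamma$ \emph{negligible} if for every $\eps>0$ there is a constant $C(\gamma,\eps)$ such that
\[
\|\mu(\gamma)\|\le\eps V+C(\gamma,\eps)
\]
for all $n$ and all actions and base points as above.
\end{defn}

Since $\delta$ is a homomorphism and $\ell$ is symmetric and subadditive, the negligible elements form a subgroup of $F'$.

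\begin{lem}
\label{lem:normal}
The subgroup of negligible elements is normal in $F$.
\end{lem}

\begin{proof}
Let $\gamma\ne1$ be negligible and let $s\in S\cup S^{-1}$.
Let $m\ge1$ satisfy $N=2^m\ge|\gamma|$, and put $g=s_k$ and $e=\gamma_k$.
By Lemma \ref{lem:straight}, the points $go$ and $ego$ lie within $\sqrt{m\Delta_m(g)}$ of $[o,g^No]_{1/N}$ and $[eo,eg^No]_{1/N}$, respectively.
So \eqref{eq:convex} gives
\[
\ell(g^{-1}eg)=d(go,ego)\le2\sqrt{m\Delta_m(g)}+\ell(e)+\frac1N\,\ell(g^{-N}eg^N).
\]
By Lemma \ref{lem:geometry}(i), the element $g^{-N}eg^N$ of $F'$ has length at most $C_0(|\gamma|/N)^{1/r}N2^k$.
Multiplying by $2^{-k}$ and using Lemma \ref{lem:shift}, we obtain
\[
\|\mu(s^{-1}\gamma s)\|\le\|\mu(\gamma)\|+2C_0(|\gamma|/N)^{1/r}V+O(1).
\]
As $N$ can be taken as large as we please, $s^{-1}\gamma s$ is negligible.
\end{proof}

We come to the main step.

\begin{prop}
\label{prop:commutator}
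For $a,b\in S$, the commutator $[a,b]$ is negligible.
\end{prop}

\begin{proof}
Let $m,p,q$ be positive integers, to be chosen at the end, and put
\[
N=2^m,\qquad P=2^p,\qquad K=2^q,\qquad M=PK.
\]
The term $k=0$ of $\mu([a,b])$ is at most $4$, so we only consider $k\ge1$, and we set the zeroth terms of the sequences below equal to $0$.
Write $h=a_k$, $g=b_k$ and $f=b_{k-1}$, so that $g=f^2$.
We have to estimate $\ell([a,b]_k)=d(gho,hgo)$.

For $\sigma=\pm1$, put $h_\sigma=h^{\sigma M}$ and $x_\sigma=h_\sigma o$.
Let $y_\sigma$ be the point obtained from $x_\sigma$ by Lemma \ref{lem:average}, and put
\[
w_\sigma=[o,y_\sigma]_{1/M}.
\]

\emph{Step 1: $g$ moves $w_\sigma$ hardly further than it moves $o$.}
We have $d_{g^K}(x_\sigma)=\ell(g^Ke)$ with $e=[g^K,h_\sigma]\in F'$.
Here $g^K=b_{k+q}$ and $|e|\le4P\,2^{k+q}$.
Hence
\[
d_g(y_\sigma)^2\le K^{-2}\bigl(\ell(g^K)^2+4^{k+q}\xi_{k+q}(b,4P)\bigr)\le\ell(g)^2+4^k\xi_{k+q}(b,4P).
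\]
By the convexity of $d_g^2$,
\begin{equation}
\label{eq:upper}
d_g(w_\sigma)^2\le\ell(g)^2+\theta_k^2,\qquad\text{where }\ \theta_k=2^k\sqrt{\xi_{k+q}(b,4P)/M}.
\end{equation}
The shift by $q$ changes the sum in Proposition \ref{prop:secondorder} by $O(1)$, and $288\cdot16<68^2$.
Therefore
\begin{equation}
\label{eq:theta}
\|(2^{-k}\theta_k)_k\|\le68\sqrt{P/K}\;V+O(1).
\end{equation}

\emph{Step 2: $w_\sigma$ is close to $h^\sigma o$.}
Put $\eta_k=\max_\sigma d(w_\sigma,h^\sigma o)$.
Comparing both points with $[o,x_\sigma]_{1/M}$, by means of \eqref{eq:convex} and Lemma \ref{lem:straight}, we find
\[
d(w_\sigma,h^\sigma o)\le\frac1M\,d(x_\sigma,y_\sigma)+\sqrt{(p+q)\Delta_{p+q}(h)}.
\]
Let $0\le i<q$ and $u=f^{2^i}=b_{k-1+i}$.
We compare $\midp(u^{-1}x_\sigma,ux_\sigma)$ with $h_\sigma\midp(u^{-1}o,uo)$.
By \eqref{eq:convex} and \eqref{eq:midpoint},
\[
d\bigl(x_\sigma,\midp(u^{-1}x_\sigma,ux_\sigma)\bigr)\le\sqrt{\Delta_1(u)}+\tfrac12\ell([u,h_\sigma])+\tfrac12\ell([u^{-1},h_\sigma]).
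\]
By Lemma \ref{lem:geometry}(i), with $t=2^{k+i}$ and $T=M2^k$, both commutators have length at most $c_i2^k$, where $c_i=C_0(2^i/M)^{1/r}M$.
So Lemma \ref{lem:average} gives
\[
d(x_\sigma,y_\sigma)\le\sum_{i=0}^{q-1}\Bigl(\sqrt{\Delta_1(b_{k-1+i})}+2^kv_k(c_i)\Bigr).
\]
Summing a geometric series shows that $\sum_{i<q}2c_i/M\le C_1P^{-1/r}$, where $C_1=2C_0/(2^{1/r}-1)$.
Thus, by Lemma \ref{lem:shift},
\begin{equation}
\label{eq:eta}
\|(2^{-k}\eta_k)_k\|\le C_1P^{-1/r}\,V+O(1).
\end{equation}
Observe that the coefficient of $V$ does not depend on $K$.

\emph{Step 3: the $g$-orbit of $w_1$ is almost straight.}
Let $w=\midp(w_{-1},w_1)$.
By \eqref{eq:convex} and \eqref{eq:midpoint}, we have $d(w,o)\le\eta_k+\sqrt{\Delta_1(h)}$.
Convexity and Lemma \ref{lem:minimal} give
\[
\tfrac12\sum_\sigma d_{g^N}(w_\sigma)^2\ge d_{g^N}(w)^2\ge\ell(g^N)^2-2\Delta_1(g^N)-2d(w,o)^2.
\]
Combining this with \eqref{eq:upper} and \eqref{eq:telescope}, we get
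\begin{align*}
\sum_\sigma\Delta_m(g,w_\sigma)
&\le2\theta_k^2+2\Delta_m(g)+4N^{-2}\Delta_1(g^N)+4N^{-2}d(w,o)^2\\
&\le2\theta_k^2+4\Delta_{m+1}(g)+4d(w,o)^2.
\end{align*}
Both defects on the left are non-negative, so
\begin{equation}
\label{eq:defect}
\sqrt{\Delta_m(g,w_1)}\le2\theta_k+2\eta_k+2\sqrt{\Delta_{m+1}(g)}+2\sqrt{\Delta_1(h)}.
\end{equation}

\emph{Step 4: conclusion.}
By Lemma \ref{lem:straight}, the point $gw_1$ lies within $\sqrt{m\Delta_m(g,w_1)}$ of $[w_1,g^Nw_1]_{1/N}$, and $hgo$ lies within $\sqrt{m\Delta_m(g)}$ of $[ho,hg^No]_{1/N}$.
The endpoints of these two segments satisfy
\[
d(w_1,ho)\le\eta_k,\qquad d(g^Nw_1,hg^No)\le\eta_k+\ell([h,g^N]).
\]
Since also $d(gho,gw_1)\le\eta_k$, inequality \eqref{eq:convex} shows that
\[
d(gho,hgo)\le2\eta_k+\sqrt{m\Delta_m(g,w_1)}+\sqrt{m\Delta_m(g)}+\frac1N\,\ell([h,g^N]).
\]
By Lemma \ref{lem:geometry}(i), $|[h,g^N]|\le C_0N^{1-1/r}2^k$.
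We now multiply by $2^{-k}$ and take norms.
The bending terms contribute $O(1)$, so \eqref{eq:theta}, \eqref{eq:eta}, \eqref{eq:defect} and Lemma \ref{lem:shift}(i) give
\[
\|\mu([a,b])\|\le\Bigl(2C_0N^{-1/r}+(2+2\sqrt m)\,C_1P^{-1/r}+136\sqrt{mP/K}\Bigr)V+O(1).
\]
Given $\eps>0$, choose first $m$, then $p$ and then $q$, so that each of the three terms in the bracket is at most $\eps/3$.
These choices depend only on $F$ and $\eps$.
\end{proof}

\begin{cor}
\label{cor:negligible}
Every element of $F'$ is negligible.
\end{cor}

\begin{proof}
The group $F'$ is the normal closure of the commutators $[a,b]$ with $a,b\in S$.
Apply Lemma \ref{lem:normal} and Proposition \ref{prop:commutator}.
\end{proof}

\section{The commutator inequality}
\label{sec:inequality}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $S$ fixes $o$ there is nothing to prove.
Otherwise we rescale $X$ so that $\max_s\ell(s)=1$.

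First let $\Gamma=F$ be free nilpotent on $S$, and keep the notation of Section \ref{sec:negligible}.
Fix $j\ge0$ with $2C_02^{-j}\le\frac14$, and let $E$ be the finite set of all $\gamma\in F'$ with $|\gamma|\le C_0(1+2^j)$.
Let $k\ge j$.
By Lemma \ref{lem:geometry}(iii), each $e\in F'$ with $|e|\le2^k$ can be written as $\gamma_{k-j}e'$ with $\gamma\in E$, $e'\in F'$ and $|e'|\le C_02^{-j}2^k$.
Hence
\[
v_k(1)\le\sum_{\gamma\in E}2^{-(k-j)}\ell(\gamma_{k-j})+v_k(C_02^{-j}).
\]
The terms with $k<j$ are at most $1$.
So Lemma \ref{lem:shift}(i) gives
\[
V\le\sum_{\gamma\in E}\|\mu(\gamma)\|+\tfrac14V+O(1).
\]
Corollary \ref{cor:negligible}, with $\eps=1/(4\,\#E)$, now yields $V\le\frac12V+O(1)$.
As $V$ is finite, it is bounded in terms of $F$ alone.
Letting $n\to\infty$ proves the theorem for $F$.

In general, let $\pi\colon F\to\Gamma$ be the natural surjection from a free nilpotent group on $S$.
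We claim that every $e\in\Gamma'$ has a preimage in $F'$ of length at most $C_2|e|$, where $C_2$ depends only on $\Gamma$ and $S$.
Choose $\rho_1,\dots,\rho_l\in\ker\pi$ whose images form a basis of the image of $\ker\pi$ in $F/F'=\ZZ^S$.
Let $\tilde e\in F$ be a preimage of $e$ with $|\tilde e|=|e|$.
Since $\pi(F')=\Gamma'$, we have $\tilde e\in F'\ker\pi$.
So there are unique integers $n_i$ such that $\tilde e\rho_1^{n_1}\cdots\rho_l^{n_l}\in F'$.
They depend linearly on the image of $\tilde e$ in $\ZZ^S$, and hence are bounded by a constant multiple of $|e|$.
This proves the claim.
Now let $F$ act through $\pi$.
The inequality for $\Gamma$ follows from that for $F$ after a bounded shift of the index $k$.
\end{proof}

To pass from actions to arbitrary maps, we use a standard construction.
Let $X$ be a $\CAT$ space and let $y\in X$.
Let $Y$ be the set of maps $\Gamma\to X$ which equal $y$ outside a finite set, with the metric
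\[
d_Y(f,f')^2=\sum_{x\in\Gamma}d(f(x),f'(x))^2.
\]
This is a directed union of finite products of copies of $X$, so it is a $\CAT$ space.
The group $\Gamma$ acts on it isometrically by $(\gamma f)(x)=f(x\gamma)$.

\begin{proof}[Proof of Corollary \ref{cor:heisenberg}]
Apply Theorem \ref{thm:main} to the point $f$ of $Y$.
There is an integer $i\ge0$ such that $|z^j|\le2^{k+i}$ whenever $4^k\le j<4^{k+1}$.
The sum of $j^{-2}$ over this range is at most $3\cdot4^{-k}$, and the result follows.
\end{proof}

We also need a version for maps that are only defined on a ball.

\begin{cor}
\label{cor:local}
Let $\Gamma$ be a finitely generated nilpotent group.
There is a constant $C$ such that, for every $R\ge1$ and every $1$-Lipschitz map $f$ from $B(4R)$ to a $\CAT$ space,
\[
\sum_{k\colon 1\le2^k\le R}4^{-k}\max_{e\in\Gamma',\,|e|\le2^k}\ \frac1{\#B(R)}\sum_{x\in B(R)}d(f(xe),f(x))^2\le C.
\]
\end{cor}

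\begin{proof}
Let $y=f(1)$ and $\tau(x)=\min\{1,\max\{0,3-|x|/R\}\}$.
Define $\tilde f\in Y$ by $\tilde f(x)=[y,f(x)]_{\tau(x)}$ for $x\in B(4R)$, and $\tilde f(x)=y$ otherwise.
Then $\tilde f=f$ on $B(2R)$, and $\tilde f(x)=y$ whenever $|x|\ge3R$.
If $s\in S$ and $\tilde f(xs)\ne\tilde f(x)$, then both $x$ and $xs$ lie in $B(4R)$, and \eqref{eq:convex} gives
\[
d(\tilde f(xs),\tilde f(x))\le d(f(xs),f(x))+|\tau(xs)-\tau(x)|\,d(y,f(x))\le5.
\]
Hence $d_Y(\tilde f,s\tilde f)^2\le25\,\#B(4R)$.
On the other hand, if $|e|\le R$ then $d_Y(\tilde f,e\tilde f)^2\ge\sum_{x\in B(R)}d(f(xe),f(x))^2$.
Apply Theorem \ref{thm:main} to $\tilde f$ and use \eqref{eq:doubling}.
\end{proof}

\section{Distortion and compression}
\label{sec:distortion}

In this section $G$ is a finitely generated group of polynomial growth which is not virtually abelian.
All our lower bounds are instances of the next result.

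\begin{prop}
\label{prop:lower}
There are constants $\kappa,C>0$ such that, if a $1$-Lipschitz map $f$ from $B(R)\subseteq G$ to a $\CAT$ space has compression at least $\omega$, then
\[
\sum_{k\colon 1\le2^k\le\kappa R}4^{-k}\omega(2^k)^2\le C.
\]
\end{prop}

\begin{proof}
Let $\Gamma$ be a torsion-free nilpotent subgroup of finite index in $G$, with a word metric of its own.
There is $\Lambda\ge1$ with $\Lambda^{-1}|\gamma|_G\le|\gamma|_\Gamma\le\Lambda|\gamma|_G$ for all $\gamma\in\Gamma$.
As $\Gamma$ is not abelian, $\Gamma'$ contains an element $z$ of infinite order.
For $k\ge0$, let $e(k)$ be the first positive power of $z$ with $|e(k)|_G\ge2^k$.
Then $|e(k)|_G\le2^k+|z|_G$, so $|e(k)|_\Gamma\le2^{k+j}$ for some $j\ge0$ independent of $k$.

Put $\rho=R/(4\Lambda)$ and $\kappa=2^{-j}/(4\Lambda)$.
We may assume $\rho\ge1$, as otherwise the sum is empty.
The map $f$ is defined and $\Lambda$-Lipschitz on the ball of radius $4\rho$ in $\Gamma$.
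If $2^k\le\kappa R$, then $2^{k+j}\le\rho$, and $d(f(xe(k)),f(x))\ge\omega(2^k)$ for all $x\in\Gamma$ with $|x|_\Gamma\le\rho$.
Now apply Corollary \ref{cor:local}, after rescaling the target.
\end{proof}

The matching embeddings are known \cite{assouad}, \cite{tessera}.
We include the short construction.

\begin{lem}
\label{lem:upper}
There is a constant $c>0$ with the following property.
For each square-summable sequence $(\alpha_k)_{k\ge0}$ of non-negative numbers, there is a map $\Phi$ from $G$ to Hilbert space such that
\[
\|\Phi(x)-\Phi(y)\|^2\le\sum_k\alpha_k^2\min\{d(x,y),2^k\}^2
\]
for all $x,y\in G$, and $\|\Phi(x)-\Phi(y)\|\ge c\,\alpha_k2^k$ whenever $d(x,y)\ge2^k$.
\end{lem}

\begin{proof}
Define $\varphi_k\colon G\to\ell_2(G)$ by
\[
\varphi_k(x)=\bigl(\#B(2^k)\bigr)^{-1/2}\max\{0,\,2^{k-1}-d(x,\cdot)\}.
\]
If $x$ and $y$ are adjacent, the two maxima differ by at most $1$, and they both vanish outside $xB(2^k)$.
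So $\varphi_k$ is $1$-Lipschitz.
Also $\|\varphi_k(x)\|\le2^{k-1}$, and $\|\varphi_k(x)\|\ge c\,2^k$ by \eqref{eq:doubling}.
If $d(x,y)\ge2^k$, then $\varphi_k(x)$ and $\varphi_k(y)$ have disjoint supports.
Take $\Phi(x)=\bigoplus_k\alpha_k(\varphi_k(x)-\varphi_k(1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:distortion}]
(i). A map of distortion at most $D$ from $B(R)$ to a $\CAT$ space becomes, after rescaling the target, a $1$-Lipschitz map with compression at least $t/D$.
Proposition \ref{prop:lower} gives $\log_2(\kappa R)\le CD^2$.
Since also $D\ge1$, the lower bound follows.
For the upper bound, apply Lemma \ref{lem:upper} with $\alpha_k=1$ for $2^k\le2R$ and $\alpha_k=0$ otherwise.

(ii). Suppose $D^{-1}d(x,y)^{1-\eps}\le d(f(x),f(y))\le d(x,y)^{1-\eps}$ for all $x,y\in G$.
Then $f$ is $1$-Lipschitz for $d$.
Letting $R\to\infty$ in Proposition \ref{prop:lower}, we get $\sum_k4^{-\eps k}\le CD^2$, and this sum is of order $1/\eps$.
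For the upper bound, take $\alpha_k=2^{-\eps k}$ in Lemma \ref{lem:upper}, and note that $\sum_k4^{-\eps k}\min\{t,2^k\}^2$ is at most a constant multiple of $t^{2-2\eps}/\eps$ for $t\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compression}]
As $\omega$ is monotone, (iii) is equivalent to the convergence of $\sum_k4^{-k}\omega(2^k)^2$.
So (i) implies (iii), by Proposition \ref{prop:lower} with $R\to\infty$.
Lemma \ref{lem:upper} with $\alpha_k=\omega(2^{k+1})/(c\,2^k)$ shows that (iii) implies (ii).
Finally, (ii) implies (i) because Hilbert space is $\CAT$.
\end{proof}

\begin{rem}
The implication (i) $\Rightarrow$ (iii) also holds in the setting of \cite{pauls}, that is, for a simply connected nilpotent Lie group $L$ of class $r\ge2$ with a left-invariant Riemannian metric.
No lattice is needed.
Choose $r$ elements of $L$ whose iterated commutator $z$ is non-trivial, and let $\Gamma$ be the subgroup they generate, which need not be discrete.
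The inclusion $\Gamma\to L$ is Lipschitz for the word metric.
The element $z^{2^{rk}}$ is the iterated commutator of the $2^k$-th powers of the generators, so its word length is at most a constant times $2^k$.
Its distance from $1$ in $L$ is of order $2^k$, by \cite{guivarch}.
Now apply Corollary \ref{cor:local} to the restriction of the given map to $\Gamma$, and let $R\to\infty$.
\end{rem}

\section{Examples}
\label{sec:ex}

Our first example shows that square-summability is the only constraint on the decay of the terms in Theorem \ref{thm:main}.

\begin{ex}
Let $\Gamma$ be a finitely generated nilpotent group with $\Gamma'$ infinite, and let $(\alpha_k)$ be any square-summable sequence of non-negative numbers.
The maps $\varphi_k$ in Lemma \ref{lem:upper} are equivariant for the left regular representation.
So $\Phi$ is the orbit map of the origin $o$ for an affine isometric action of $\Gamma$ on Hilbert space.
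For this action, $d(o,eo)\ge c\,\alpha_k2^k$ for every $e\in\Gamma'$ with $|e|\ge2^k$.
\end{ex}

The remaining two examples concern the hypotheses on the space and on the group.

\begin{ex}
For $2<p<\infty$, the space $\ell_p$ is uniformly convex and satisfies \eqref{eq:convex}.
Replacing $\ell_2$ by $\ell_p$ and the exponent $-1/2$ by $-1/p$ in the proof of Lemma \ref{lem:upper}, we embed $B(R)$ into $\ell_p$ with distortion of order at most $(\log R)^{1/p}$.
So Theorem \ref{thm:distortion} does not extend to spaces of non-positive curvature in the sense of Busemann.
\end{ex}

\begin{ex}
Let $\Gamma=\ZZ^2\rtimes_A\ZZ$, where $A\in\mathrm{SL}_2(\ZZ)$ has trace greater than $2$.
This is a cocompact lattice in the Lie group Sol, which acts on the product of two hyperbolic planes with quasi-isometrically embedded orbits (see \cite{EFW}).
The subgroup $\Gamma'$ has elements of infinite order, so for this action the terms of the series in Theorem \ref{thm:main} stay away from $0$ for large $k$.
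Thus the theorem fails for polycyclic groups.
\end{ex}

\end{document}
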